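\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bbA}{\mathbb{A}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Singular times and infinite time for the nematic flow]{Continuity at Singular Times and Convergence at Infinite Time for the Two Dimensional Nematic Liquid Crystal Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

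\begin{document}

\begin{abstract}
We study finite energy solutions of the simplified Ericksen--Leslie system in a bounded planar domain. Under Dirichlet or partially free boundary conditions, we prove that the director is continuous up to the boundary at every singular time. In a simply connected domain with partially free boundary, we prove that the whole solution converges as $t\to\infty$, possibly with bubbling, to a rigidly rotating harmonic map, and that all such states are stable. Nothing is assumed about the size of the energy or the type of the bubbles, and the curve supporting the boundary values need not be analytic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\RR^2$ be a bounded connected domain with smooth boundary. We study the following model of a nematic liquid crystal:
\begin{equation}\label{LCF}
\begin{cases}
u_t+u\cdot\nabla u-\Delta u+\nabla P=-\nabla\cdot S(d)\\
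\nabla\cdot u=0\\
d_t+u\cdot\nabla d=\tau(d)
\end{cases}
\quad\text{in }\Omega\times(0,\infty).
\end{equation}
The unknowns are the velocity $u$, the pressure $P$, and the director $d$, which takes values in $\SS^2\subset\RR^3$. The elastic stress and the tension field are
\[
S(d)=\nabla d\odot\nabla d-\tfrac12|\nabla d|^2\mathbb I_2,\qquad \tau(d)=\Delta d+|\nabla d|^2d .
\]
On $\partial\Omega$ we impose either the Dirichlet condition
\begin{equation}\label{D}\tag{D}
u=0,\qquad d=g,
\end{equation}
with $g\in C^\infty(\partial\Omega,\SS^2)$, or the partially free boundary condition
\begin{equation}\label{F}\tag{F}
u\cdot\nu=0,\qquad (\DD u\,\nu)_{\rm tan}=0,\qquad d\in\Sigma,\qquad \partial_\nu d\perp T_d\Sigma .
\end{equation}
Here $\nu$ is the outer normal, $\DD u$ is the symmetric part of $\nabla u$, and $\Sigma\subset\SS^2$ is a smooth simple closed curve.

\medskip

Lin \cite{Lin89} obtained \eqref{LCF} as a reduction of the Ericksen--Leslie equations. Under \eqref{D}, Lin, Lin and Wang \cite{LLW} constructed global weak solutions that are classical outside finitely many times, as Struwe \cite{Struwe} had done for the harmonic map heat flow. Uniqueness was shown in \cite{LW10}. Condition \eqref{F} comes from \cite{LSWZ}, and Sire, Wu and Zhou \cite{SWZ} proved existence and uniqueness under \eqref{F} when $\Sigma$ is the equator. Singularities occur under both conditions \cite{LLWWZ,LSWZ}.

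This theory leaves two basic questions. At a singular time the flow is restarted from a weak limit in $H^1$. Is this limit continuous, or can the collapse of bubbles leave a discontinuity in the director? As $t\to\infty$, the solution converges along a sequence of times. Does the whole solution converge? In \cite{SWZ} it is also asked how the data determine the limit, and whether the limit is stable.

For the harmonic map heat flow into general smooth targets, Topping showed that continuity and convergence can both fail \cite{Top04b,Top97}. Both are conjectured to hold for analytic targets; see \cite{Top04b,Rupflin}. Convergence of flows between round two-spheres was proved by Topping \cite{Top97,Top04a} under hypotheses on the bubbles, and by Waldron \cite{Wal1} when some weak limit is nonconstant. Continuity at singular times was proved by Waldron \cite{Wal2} for the target $\SS^2$, and by Rupflin, Waldron and Woodward \cite{RWW} for isolated bubbles in analytic targets. The argument of \cite{Wal2} rests on Struwe's monotonicity formula, which is not available for \eqref{LCF}. The closest result we know for the coupled system is that of Wang and Xu \cite{WX}. They prove convergence on the domain $\SS^2$ when the limit and all bubbles have the same orientation.

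\medskip

We write $e(d)=\frac12|\nabla d|^2$ and $E(d)=\int_\Omega e(d)$. The total energy $\Ee$ and the dissipation $\Dd\ge0$ are defined by
\[
\Ee(t)=\tfrac12\|u(t)\|_{L^2}^2+E(d(t)),\qquad \Dd(t)^2=2\|\DD u(t)\|_{L^2}^2+\|\tau(d(t))\|_{L^2}^2 .
\]
Let $U_1,U_2$ be the components of $\SS^2\setminus\Sigma$, with areas $a_1,a_2$. The possible bubble energies lie in the locally finite set
\[
\Vv=\{n_1a_1+n_2a_2:n_1,n_2\in\mathbb N_0\}\ \text{ under \eqref{F}},\qquad \Vv=4\pi\mathbb N_0\ \text{ under \eqref{D}}.
\]
A map $d\in C^2(\overline\Omega,\SS^2)$ is called \emph{admissible} if it satisfies the boundary condition for the director.

\begin{definition}\label{def}
A pair $(u,d)$ is a \emph{Struwe solution} if there are times $0=T_0<T_1<\dots<T_L$ such that:
\begin{enumerate}
\item for $t\notin\{T_i\}$, it solves \eqref{LCF} and the boundary condition classically, and is of class $C^{2,1}$ up to $\partial\Omega$;
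\item the map $[0,\infty)\ni t\mapsto(u(t),d(t))\in L^2\times H^1$ is weakly continuous, and strongly continuous from the right.
\end{enumerate}
\end{definition}

The solutions constructed in \cite{LLW} and \cite[Theorem 1.3]{SWZ}, for all finite energy data, are of this kind. Our first theorem shows that the director never becomes discontinuous.

\begin{theorem}[Continuity at singular times]\label{ThmA}
Let $(u,d)$ be a Struwe solution under \eqref{D} or \eqref{F}, and let $T=T_i>0$. For every $K>0$ there is a constant $C$ with the following properties.
\begin{enumerate}
\item The map $d(\cdot,T)$ is continuous on $\overline\Omega$, and
\[
|d(x,T)-d(x',T)|\le C\,\big|\log|x-x'|\big|^{-K}\qquad\text{for }0<|x-x'|\le\tfrac12 .
\]
\item For all small $\sigma>0$ we have $\int_{T-\sigma}^{T+\sigma}\Dd^2\,dt\le C|\log\sigma|^{-K}$.
\item As $t\nearrow T$, we have $u(t)\to u(T)$ in $L^2$, and $E(d(t))\to E(d(T))+q$ for some $q\in\Vv$.
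\end{enumerate}
\end{theorem}

Now let $\Omega$ be simply connected and assume \eqref{F}. If $\Omega$ is a disk, we center it at the origin and put
\[
\omega=\int_\Omega u(x,0)\cdot x^\perp\,dx\Big/\int_\Omega|x|^2\,dx,\qquad x^\perp=(-x_2,x_1).
\]
Otherwise we put $\omega=0$. With $R_\phi$ the rotation by the angle $\phi$, define
\begin{equation}\label{frame}
\tilde u(x,t)=R_{-\omega t}\,u(R_{\omega t}x,t)-\omega x^\perp,\qquad \tilde d(x,t)=d(R_{\omega t}x,t).
\end{equation}

\begin{theorem}[Eternal behavior]\label{ThmB}
Let $\Omega$ be simply connected, and let $(u,d)$ be a Struwe solution under \eqref{F} with $\Ee(0)\le\Lambda$. There are $C,\epsilon>0$, depending only on $\Omega,\Sigma,\Lambda$, such that:
\begin{enumerate}
\item $\int_0^\infty\Dd\,dt\le C$;
\item there is an admissible map $d_\infty$, holomorphic or antiholomorphic, with
\[
\|\tilde u(t)\|_{L^2}+\|\tilde d(t)-d_\infty\|_{L^2}=O(t^{-\epsilon})\qquad\text{as }t\to\infty;
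\]
\item $\tilde d(t)\rightharpoonup d_\infty$ in $H^1$, and $E(d(t))\to E(d_\infty)+q$ for some $q\in\Vv$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Stability]\label{ThmC}
Let $\Omega$ be simply connected and assume \eqref{F}. Let $d_*$ be an admissible harmonic map, and let $\omega_*\in\RR$, with $\omega_*=0$ unless $\Omega$ is a disk. For every $\epsilon>0$ there is $\eta>0$ such that every Struwe solution with
\[
\|u(0)-\omega_*x^\perp\|_{L^2}+\|d(0)-d_*\|_{H^1}<\eta
\]
satisfies $\|\tilde u(t)\|_{L^2}+\|\tilde d(t)-d_*\|_{H^1}<\epsilon$ for all $t\ge0$.
\end{theorem}

These results follow from two inequalities for maps at a fixed time. The first compares an arbitrary map $d$, which may carry any configuration of bubbles, with a regular map $b$.

\begin{theorem}\label{ThmD}
Let $d$ and $b$ be admissible maps with energy at most $\Lambda$.
\begin{enumerate}
\item Under \eqref{D} or \eqref{F}, for every $\gamma\in(0,1)$,
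\begin{equation}\label{relative}
\dist\big(E(d)-E(b),\Vv\big)\le C\Big[\big(1+\|\tau(d)\|_{L^2}+\|\nabla b\|_{H^1}\big)\|d-b\|_{L^2}\Big]^\gamma .
\end{equation}
\item Under \eqref{F}, if $\Omega$ is simply connected, there is $\theta\in(0,1)$ such that
\begin{equation}\label{Loj}
\dist\big(E(d),\Vv\big)\le C\|\tau(d)\|_{L^2}^{1+\theta}.
\end{equation}
\end{enumerate}
The constants depend only on $\Omega$, on $\Sigma$ or $g$, on $\Lambda$, and in \eqref{relative} on $\gamma$.
\end{theorem}

\begin{remark}
\noindent
\begin{enumerate}
\item On a disk, $\big(\omega x^\perp,d_*(R_{-\omega t}x)\big)$ is a solution for every $\omega$ and every admissible harmonic map $d_*$. So the rotating frame cannot be omitted. This example also shows that \cite[Theorem 1.6]{SWZ}, which allows only constant directors on a disk when the limiting velocity is nonzero, has to be amended. The identity $u_\infty\cdot\nabla d_\infty=0$ used there fails for these solutions.

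\item The proofs apply unchanged to the harmonic map heat flow, obtained by dropping the first equation of \eqref{LCF} and putting $u=0$. For this flow, global solutions exist for every $\Sigma$ by \cite{Ma}. In the setting of Theorem \ref{ThmB}, the measures $e(d(t))\,dx$ then converge as well, because $|\frac{d}{dt}\int\varphi\,e(d)|\le C\|\varphi\|_{C^1}(\Dd+\Dd^2)$.

\item Three things are not proved here. We do not construct Struwe solutions of the coupled system for curves other than the equator. We do not prove Theorem \ref{ThmB} under \eqref{D} or in multiply connected domains. For the coupled system, we do not show that the points where energy concentrates converge as $t\to\infty$.
\end{enumerate}
\end{remark}

The main difficulty caused by the fluid is that an $H^1$ velocity need not be bounded, so the energy estimate does not prevent a small bubble from moving very fast. Our proofs never locate the bubbles, and use neither bubble trees nor local energy inequalities. We show instead that the regularized logarithms of $|\partial d|$ and $|\bar\partial d|$ obey bounds depending only on the energy. A level set of their difference divides $\Omega$ into an almost holomorphic and an almost antiholomorphic region, and the image of the interface is short. The isoperimetric inequality on the target then quantizes the energy. For Theorem \ref{ThmA} we apply \eqref{relative} to one time before and one time after the singularity.

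Several ingredients come from earlier work. The splitting of $\nabla d$ and the control of the Hopf differential by the tension are taken from Topping \cite{Top97,Top04a}. For maps between round spheres, Waldron \cite{Wal1} proved \eqref{Loj} with $\theta=0$ in general, and with $\theta>0$ for maps that are not nearly constant on an open set. The passage from such inequalities to convergence is due to Simon \cite{Simon}, and their use at finite singular times to Waldron \cite{Wal2}. Lemma \ref{lem:log} regularizes the classical formula for $\Delta\log|\partial d|$ (see \cite{SY}), and treats it by the truncation method for $L^1$ data of \cite{BG}.

\medskip

Section \ref{sec2} collects preliminary estimates. Sections \ref{sec3} and \ref{sec4} prove Theorem \ref{ThmD}, and Sections \ref{sec5} and \ref{sec6} treat the flow.

\section{Notations and preliminaries}\label{sec2}

All energies are at most $\Lambda$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ with $C$ as in Theorem \ref{ThmD}, and $A\simeq B$ if also $B\lesssim A$. The $L^p(\Omega)$ norm is $\|\cdot\|_p$. The arclength derivative along $\partial\Omega$, with $\Omega$ on the left, is $\partial_s$.

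We use the Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|f\|_p\lesssim\|f\|_2^{2/p}\|f\|_{H^1}^{1-2/p}\quad(2\le p<\infty),\qquad \|f\|_\infty\lesssim\|f\|_2^{1/2}\|f\|_{H^2}^{1/2}.
\end{equation}
With Morrey's inequality they give, for a map $b$ of energy at most $\Lambda$,
\begin{equation}\label{Morrey}
[b]_{C^\gamma(\overline\Omega)}\lesssim\|\nabla b\|_{2/(1-\gamma)}\lesssim\|\nabla b\|_{H^1}^\gamma .
\end{equation}
If $U$ is a connected Lipschitz domain in a surface, $f\in BV(U)$, and $\bar f$ is a median of $f$, then the Sobolev--Poincar\'e inequality reads
\begin{equation}\label{SP}
\|f-\bar f\|_{L^2(U)}\le C_U|Df|(U).
\end{equation}

Let $\mathbf V$ be the space of divergence free $H^1$ fields that are tangent to $\partial\Omega$ under \eqref{F}, or vanish on $\partial\Omega$ under \eqref{D}. Let $\bbA\ge1$ be the self-adjoint operator, on the $L^2$ closure of $\mathbf V$, defined by the form $\int(v\cdot v'+2\DD v:\DD v')$ on $\mathbf V$.

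\begin{lemma}[Korn's inequality and Stokes regularity]\label{lem:Stokes}
We have $\|\bbA^{1/2}v\|_2\simeq\|v\|_{H^1}$ on $\mathbf V$, and $\|v\|_{H^2}\lesssim\|\bbA v\|_2$ on the domain of $\bbA$. If $v\in\mathbf V$ is orthogonal in $L^2$ to all rigid motions in $\mathbf V$, then $\|v\|_{H^1}\lesssim\|\DD v\|_2$.
\end{lemma}
\begin{proof}
The first assertion is Korn's inequality, and the last follows from it by compactness. For the $H^2$ estimate, see \cite{Temam} under \eqref{D} and \cite{BdV} under \eqref{F}.
\end{proof}

We have $\nabla\cdot S(d)=(\nabla d)^T\tau(d)$, and under \eqref{F} the vector $S(d)\nu$ is normal to $\partial\Omega$. Integration by parts therefore gives, for $t\notin\{T_i\}$,
\begin{equation}\label{laws}
\Ee'=-\Dd^2,\qquad \frac{d}{dt}\int_\Omega u\cdot\varphi=\int_\Omega\big(u\otimes u-2\DD u+S(d)\big):\nabla\varphi\quad(\varphi\in\mathbf V).
\end{equation}
By Definition \ref{def}(2), the second identity can be integrated across the times $T_i$, and $\Ee$ is nonincreasing on $[0,\infty)$. In particular $\int_0^\infty\Dd^2\le\Lambda$.

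\begin{lemma}[Estimate of the velocity]\label{lem:velocity}
If $[t_0,t]$ contains none of the times $T_i$, then
\[
\big\|u(t)-\exp(-(t-t_0)\bbA)u(t_0)\big\|_2^2\lesssim\int_{t_0}^t\big(\|u\|_{H^1}^2+\|\tau(d)\|_2^2\big).
\]
\end{lemma}
\begin{proof}
Let $z$ be the difference on the left. It solves $z_t+\bbA z=G$ weakly, where $G=u-u\cdot\nabla u-(\nabla d)^T\tau(d)$ satisfies $\|G\|_1\lesssim\|u\|_{H^1}+\|\tau(d)\|_2$. For $n\ge0$, let $z_n$ be the spectral projection of $z$ onto $4^n\le\bbA<4^{n+1}$. By \eqref{GN} and Lemma \ref{lem:Stokes}, $\|z_n\|_\infty\lesssim2^n\|z_n\|_2$. Testing with $z_n$ gives
\[
\|z_n(t)\|_2\lesssim\int_0^{t-t_0}2^n\exp(-4^nr)\,\|G(t-r)\|_1\,dr .
\]
Since $\int_0^\infty2^nr^{-1/2}\exp(-4^nr)\,dr=\sqrt\pi$, the Cauchy--Schwarz inequality yields
\[
\|z_n(t)\|_2^2\lesssim\int_0^{t-t_0}2^nr^{1/2}\exp(-4^nr)\,\|G(t-r)\|_1^2\,dr .
\]
Now sum over $n$, using $\sum_n2^nr^{1/2}\exp(-4^nr)\lesssim1$.
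\end{proof}

\begin{lemma}[$H^2$ estimate without concentration]\label{lem:H2}
Let $\mathcal K\subset H^1(\Omega,\SS^2)$ be compact. Every admissible $b\in\mathcal K$ satisfies $\|b\|_{H^2}\le C(\mathcal K)(1+\|\tau(b)\|_2)$.
\end{lemma}
\begin{proof}
The difference $|\nabla^2b|^2-|\Delta b|^2$ is a sum of Jacobians. Integrating it by parts gives
\[
\|\nabla^2b\|_2^2\le\|\Delta b\|_2^2+2\Big|\int_{\partial\Omega}\partial_\nu b\cdot\partial_s^2b\Big|+C\int_{\partial\Omega}|\nabla b|^2 .
\]
Under \eqref{D}, the middle integrand is $O(|\nabla b|)$. Under \eqref{F}, the component of $\partial_s^2b$ normal to $\Sigma$ is $O(|\partial_sb|^2)$, so that integrand is $O(|\nabla b|^3)$. The trace inequality gives $\int_{\partial\Omega}|\nabla b|^3\lesssim\int_\Omega(|\nabla b|^3+|\nabla b|^2|\nabla^2b|)$. Hence
\[
\|\nabla^2b\|_2^2\lesssim1+\|\tau(b)\|_2^2+\|\nabla b\|_4^4 .
\]
By \eqref{GN}, $\|\nabla b\|_4^4\lesssim M^4+\|(|\nabla b|-M)_+\|_2^2\|\nabla b\|_{H^1}^2$ for every $M>0$. For large $M$ the first factor of the last term is small, uniformly on $\mathcal K$, and that term is absorbed.
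\end{proof}

\section{Holomorphic and antiholomorphic parts of the director}\label{sec3}

Fix an admissible map $d$, and write $\tau=\tau(d)$ and $J=d\times\cdot\,$. Define
\[
\alpha=\tfrac12(\partial_1d-J\partial_2d),\qquad \beta=\tfrac12(\partial_1d+J\partial_2d),\qquad \Phi=4\,d_z\cdot d_z ,
\]
and let $\Jj=J\partial_1d\cdot\partial_2d$ be the Jacobian. The map $d$ is holomorphic if $\beta=0$ and antiholomorphic if $\alpha=0$. We have
\begin{equation}\label{algebra}
e(d)=|\alpha|^2+|\beta|^2,\qquad \Jj=|\alpha|^2-|\beta|^2,\qquad |\Phi|=4|\alpha||\beta|,\qquad |S(d)|\le|\Phi| .
\end{equation}
We also put $\mm=\min(|\alpha|,|\beta|)^2\le|\Phi|$.

Throughout this section and the next, $\delta$ is any number such that
\begin{equation}\label{delta}
\delta>0,\qquad\delta\ge\|\tau\|_2,\qquad\text{and }\delta\ge1\text{ unless \eqref{F} holds and $\Omega$ is simply connected.}
\end{equation}
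No constant depends on $\delta$.

\begin{lemma}[Estimate of the Hopf differential]\label{lem:Hopf}
For every measurable $Z\subset\Omega$ and every $\gamma\in(0,1)$,
\[
\int_Z|\Phi|\lesssim\delta|Z|^{1/2},\qquad \|\Phi\|_{2/(2-\gamma)}\lesssim\delta^\gamma .
\]
\end{lemma}
\begin{proof}
The first bound is a weak $L^2$ estimate, and the second follows by interpolating it with $\|\Phi\|_1\lesssim1$. For the first, note that $\int_Z|z-z'|^{-1}\,dz\lesssim|Z|^{1/2}$ for every $z'$. So it suffices to write $\Phi$, in conformal charts, as the Cauchy transform of a measure of mass $O(\delta)$. We have $\Phi_{\bar z}=2\tau\cdot d_z$, and therefore $\|\Phi_{\bar z}\|_1\lesssim\delta$.

Under \eqref{D}, multiply $\nabla\cdot S(d)=(\nabla d)^T\tau$ by a smooth extension of $\nu$ and integrate. This gives $\int_{\partial\Omega}(|\partial_\nu d|^2-|\partial_sg|^2)\lesssim\delta$, and so $\int_{\partial\Omega}|\Phi|\lesssim\delta$. The Cauchy--Pompeiu formula is then the required representation.

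Under \eqref{F} we have $\partial_sd\cdot\partial_\nu d=0$, so $\Phi\,dz^2$ is real along $\partial\Omega$. If $\Omega$ is simply connected, transfer $\Phi\,dz^2$ to the unit disk by a conformal map, which is smooth up to the boundary. Extend $\Phi$ by $\Phi(z)=z^{-4}\overline{\Phi(1/\bar z)}$ for $|z|>1$. The extension is continuous, vanishes at infinity, and satisfies $\|\Phi_{\bar z}\|_{L^1(\mathbb C)}\lesssim\delta$. It is thus the Cauchy transform of $\Phi_{\bar z}$.

For general $\Omega$, multiply $\Phi$ by a real partition of unity and use Schwarz reflection in conformal boundary charts. The cutoffs add a term of mass $O(\|\Phi\|_1)$, which is $O(\delta)$ because $\delta\ge1$ in this case.
\end{proof}

\begin{lemma}[Logarithmic estimate]\label{lem:log}
There are $v_\pm\in C^1(\overline\Omega)$ with
\[
\exp v_+\simeq|\alpha|+\delta,\qquad \exp v_-\simeq|\beta|+\delta,
\]
such that $w=v_+-v_-$ satisfies
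\begin{equation}\label{layer}
\int_{\{|w|<1\}}|\nabla w|^2\lesssim1 .
\end{equation}
Under \eqref{F}, if $\bar v_\pm$ are medians of $v_\pm$, then for some $c>0$ and all $\lambda>0$,
\begin{equation}\label{JN}
\big|\{|v_\pm-\bar v_\pm|>\lambda\}\big|\lesssim\exp(-c\lambda).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: An identity.} Let $\nabla^d$ be the Levi-Civita connection on $d^*T\SS^2$. Since $\nabla^d_1\partial_2d=\nabla^d_2\partial_1d$,
\begin{equation}\label{CR}
(\nabla^d_1+J\nabla^d_2)\alpha=(\nabla^d_1-J\nabla^d_2)\beta=\tfrac12\tau .
\end{equation}
Let $\vartheta$ be a real $C^1$ one-form. Put $\nabla'=\nabla^d+\vartheta J$, and write its curvature as $[\nabla_1',\nabla_2']=kJ$. For a $C^1$ section $\psi$, define
\[
M=|\psi|^2+\delta^2,\qquad v=\tfrac12\log M,\qquad j_i=\frac{J\psi\cdot\nabla_i'\psi}{M},\qquad \varepsilon=\nabla_1'\psi+J\nabla_2'\psi .
\]
From $\nabla_2'\psi=J(\nabla_1'\psi-\varepsilon)$ we get $\nabla v=(j_2,-j_1)+R$, where $|R|\le M^{-1/2}|\varepsilon|$. A direct computation gives
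\begin{equation}\label{mu}
\mu:=\partial_1j_2-\partial_2j_1=\frac{2\delta^2}{M^2}\,J\nabla_1'\psi\cdot\nabla_2'\psi+\frac{|\psi|^2}{M}k\ \ge\ -\frac{|\varepsilon|^2}{2M}-|k| .
\end{equation}
The inequality holds because $J\nabla_1'\psi\cdot\nabla_2'\psi=|\nabla_1'\psi|^2-\nabla_1'\psi\cdot\varepsilon\ge-\frac14|\varepsilon|^2$. Second derivatives of $\psi$ cancel in \eqref{mu}, so the formula extends to $C^1$ sections by approximation. By Stokes' theorem, every Lipschitz function $\varphi$ satisfies
\begin{equation}\label{weakv}
\int_\Omega\nabla v\cdot\nabla\varphi=\int_\Omega R\cdot\nabla\varphi-\int_\Omega\mu\varphi+\int_{\partial\Omega}\varphi\,j .
\end{equation}
The inequality in \eqref{mu} and the identity \eqref{weakv} remain true if $J$ is replaced by $-J$ in the definitions of $j$ and $\varepsilon$.

We apply this to two pairs $(\psi_\pm,\vartheta_\pm)$, using $\pm J$ respectively. The resulting quantities are denoted by $v_\pm$, $j_\pm$, and so on.

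\emph{Step 2: The boundary terms.} Let $(\cos\phi,\sin\phi)$ be the unit tangent of $\partial\Omega$. On $\partial\Omega$,
\begin{equation}\label{bdry}
\exp(\phi J)\alpha=\tfrac12(\partial_sd+J\partial_\nu d),\qquad \exp(-\phi J)\beta=\tfrac12(\partial_sd-J\partial_\nu d).
\end{equation}
Fix a smooth one-form $\kappa$ on $\overline\Omega$ whose value on the unit tangent is $\partial_s\phi$.

Under \eqref{F}, let $\mathbf t$ be a unit tangent field of $\Sigma$. Fix a smooth one-form $\eta$ on $\SS^2$ with $\nabla_\xi\mathbf t=\eta(\xi)J\mathbf t$ for all $\xi\in T\Sigma$. Take
\[
\psi_+=\alpha,\qquad\psi_-=\beta,\qquad\vartheta_\pm=\pm\kappa-d^*\eta .
\]
By \eqref{bdry}, on $\partial\Omega$ the section $\psi_\pm$ is a real multiple of $\exp(\mp\phi J)\mathbf t(d)$. The latter is parallel along $\partial\Omega$ for $\nabla^d+\vartheta_\pm J$. Hence the tangential parts of $j_+$ and $j_-$ vanish on $\partial\Omega$.

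Under \eqref{D}, let $G_1,G_2:\overline\Omega\to\RR^3$ be smooth extensions of $\cos\phi\,\partial_sg$ and $-\sin\phi\,\partial_sg$. Put $\xi=G_1-(G_1\cdot d)d+d\times G_2$. Then $|\xi|\lesssim1$ and $|\nabla^d\xi|\lesssim1+|\nabla d|$, and $\exp(\phi J)\xi=\partial_sd$ on $\partial\Omega$. Take
\[
\psi_+=\alpha-\xi,\qquad\psi_-=\beta,\qquad\vartheta_\pm=\pm\kappa .
\]
By \eqref{bdry}, we have $\exp(\phi J)\psi_+=-\exp(-\phi J)\psi_-$ on $\partial\Omega$. It follows that $w=0$ on $\partial\Omega$, and that the tangential part of $j_++j_-$ vanishes there.

\emph{Step 3: The estimates.} In both cases $\exp v_\pm$ has the stated size; under \eqref{D} this uses $\delta\ge1$. By \eqref{CR},
\[
M_\pm^{-1/2}|\varepsilon_\pm|\lesssim\delta^{-1}|\tau|+1+|\nabla d|,\qquad |k_\pm|\lesssim1+|\nabla d|^2 .
\]
Thus $\|R_\pm\|_2\lesssim1$, and by \eqref{mu} the negative parts of $\mu_\pm$ have integral $O(1)$. Taking $\varphi=1$ in \eqref{weakv} gives $\int(\mu_++\mu_-)=0$. Therefore $\|\mu_\pm\|_1\lesssim1$.

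Subtract the two identities \eqref{weakv}, with $\varphi=\max(-1,\min(w,1))$. The boundary terms vanish by Step 2, and we obtain $\|\nabla\varphi\|_2^2\lesssim\|\nabla\varphi\|_2+1$. This is \eqref{layer}.

Under \eqref{F}, let $v=v_\pm$ and $\varphi_n=\min((v-\bar v-n)_+,1)$ for $n\ge0$. In the same way, \eqref{weakv} gives $\|\nabla\varphi_n\|_2\lesssim1$. Let $m_n=|\{v\ge\bar v+n\}|$. Since $0$ is a median of $\varphi_n$, inequality \eqref{SP} yields
\[
m_{n+1}\le\|\varphi_n\|_2^2\lesssim\|\nabla\varphi_n\|_1^2\lesssim m_n-m_{n+1}.
\]
So $m_n$ decays geometrically. The same argument applies to $-v$, and \eqref{JN} follows.
\end{proof}

The next lemma says that the energy lying over a region of the target is almost an integer multiple of its area.

\begin{lemma}[Counting sheets]\label{lem:count}
Let $O\subset\Omega$ be open, and let $U\subset\SS^2$ be a connected Lipschitz domain with $d(\partial O)\cap U=\emptyset$. Put $O'=O\cap d^{-1}(U)$. There is $n\in\mathbb N_0$ such that every bounded Borel function $\rho$ on $U$ satisfies
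\[
\Big|\int_{O'}\rho(d)\,e(d)-n\int_U\rho\Big|\lesssim(1+C_U^2)\,\sup|\rho|\int_{O'}(\mm+\delta^2).
\]
\end{lemma}
\begin{proof}
For $\lambda\in(-1,1)$, let $\chi=1$ on $\{w>\lambda\}$ and $\chi=-1$ elsewhere. Where $\chi=1$ we have $|\beta|\lesssim|\alpha|+\delta$, and where $\chi=-1$ we have $|\alpha|\lesssim|\beta|+\delta$. Both bounds hold on $\{|w|<1\}$. By \eqref{algebra},
\begin{equation}\label{type}
|e(d)-\chi\Jj|\lesssim\mm+\delta^2\ \text{ in }\Omega,\qquad e(d)\lesssim\mm+\delta^2\ \text{ on }\{|w|<1\}.
\end{equation}
Let $I=\int_{O'}(\mm+\delta^2)$. By the coarea formula, \eqref{layer} and \eqref{type}, we can choose $\lambda$ so that $\chi\in BV(\Omega)$ and
\[
\int_{O'}|\nabla d|\,|D\chi|\lesssim\int_{O'\cap\{|w|<1\}}|\nabla d||\nabla w|\lesssim I^{1/2}.
\]

For almost every $y\in U$, define the integer
\[
N(y)=\sum_{x\in O,\ d(x)=y}\chi(x)\sgn\Jj(x).
\]
The area formula gives $\int_UN\rho=\int_{O'}\chi\rho(d)\Jj$. Let $W$ be a smooth vector field with compact support in $U$. The one-form with components $\sigma_i=JW(d)\cdot\partial_id$ on $O$ has compact support in $O'$, and $\curl\sigma=(\dv W)(d)\Jj$. Hence
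\[
\Big|\int_UN\dv W\Big|=\Big|\int_{O'}\chi\curl\sigma\Big|\lesssim I^{1/2}\sup|W| ,
\]
that is, $|DN|(U)\lesssim I^{1/2}$.

Let $n\in\mathbb Z$ be a median of $N$. Because $N-n$ takes integer values, \eqref{SP} gives
\[
\int_U|N-n|\le\int_U|N-n|^2\lesssim C_U^2\,I .
\]
Together with \eqref{type}, this proves the estimate with $n\in\mathbb Z$. If $n<0$, the case $\rho=1$ shows that $|n||U|\lesssim(1+C_U^2)I$, and we may replace $n$ by $0$.
\end{proof}

Under \eqref{F}, the area formula shows that $\Jj=0$ almost everywhere on $d^{-1}(\Sigma)$. Thus
\begin{equation}\label{onSigma}
e(d)=2\mm\quad\text{a.e. on }d^{-1}(\Sigma).
\end{equation}
Lemma \ref{lem:count} with $O=\Omega$, $U=U_1,U_2$ and $\rho=1$ now gives
\begin{equation}\label{quant}
\dist(E(d),\Vv)\lesssim\int_\Omega(\mm+\delta^2).
\end{equation}

\section{Energy estimates and proof of Theorem \ref{ThmD}}\label{sec4}

We will test $\tau(d)$ with a vector field that points from $b$ towards $d$.

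\begin{lemma}\label{lem:field}
There are a smooth field $V(y,p)\in T_y\SS^2$, for $(y,p)\in\SS^2\times\SS^2$, and a constant $c_0>0$ such that:
\begin{enumerate}
\item $V(p,p)=0$ and $\nabla_yV(p,p)=\mathrm{Id}$;
\item the function $\rho=1-\frac12\dv_yV$ vanishes for $|y-p|\le4c_0$;
\item under \eqref{F}, $V(y,p)$ is tangent to $\Sigma$ whenever $y,p\in\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
In polar coordinates $(r,\phi)$ centered at $p$, the field $V_0=2\tan(r/2)\,\partial_r$ has divergence $2$ and satisfies (1). Near $\Sigma$, choose coordinates $(y_1,y_2)$, periodic in $y_1$, in which $\Sigma=\{y_2=0\}$ and the area form is $dy_1\,dy_2$. For $y$ close to $p$, the field $V_1=\sum_i(y_i-p_i)\partial_{y_i}$ has divergence $2$ and satisfies (1) and (3).

Let $\zeta$ be a cutoff supported in this neighborhood of $\Sigma$ and equal to $1$ on $\Sigma$. Under \eqref{D}, take $\zeta=0$. Define $V$ as $\zeta(p)V_1+(1-\zeta(p))V_0$, multiplied by a cutoff in $|y-p|$ which equals $1$ near $0$.
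\end{proof}

By the divergence theorem,
\begin{equation}\label{rhoint}
\int_{\SS^2}\rho(\cdot,p)=4\pi\quad\text{for all }p,\qquad \int_{U_i}\rho(\cdot,p)=a_i\quad\text{for }p\in\Sigma .
\end{equation}
We decrease $c_0$ so that the sets $U_i\setminus\overline{B_{3c_0}(p)}$, $p\in\Sigma$, are connected and uniformly Lipschitz. Here $B_r(p)$ is a ball in $\RR^3$.

\subsection*{Proof of Theorem \ref{ThmD}(1)}
Let $h=d-b$, $\ell=\|h\|_2$ and $B=\|\nabla b\|_{H^1}$. We prove the slightly stronger statement that, for every $\delta$ as in \eqref{delta},
\begin{equation}\label{relative2}
\dist(E(d)-E(b),\Vv)\lesssim X^\gamma,\qquad X=(\delta+B)\ell .
\end{equation}
The left side is at most $\Lambda$, so we may assume that $X$ is positive and small.

\emph{Step 1: Removing the energy near $b$.} The field $V(d,b)$ is tangent to $\SS^2$ at $d$. On $\partial\Omega$ it vanishes under \eqref{D} and is tangent to $\Sigma$ under \eqref{F}. Hence
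\[
-\int_\Omega\tau\cdot V(d,b)=\int_\Omega\sum_i\partial_id\cdot(\nabla_yV)\partial_id+\int_\Omega\sum_i\partial_id\cdot(\partial_pV)\partial_ib .
\]
The left side is $O(\delta\ell)$. The symmetric tensor $\sum_i\partial_id\otimes\partial_id$ on $T_d\SS^2$ has eigenvalues $e(d)\pm\frac12|\Phi|$, and $\nabla_yV=\mathrm{Id}+O(|h|)$. So the first integrand on the right is
\[
2\big(1-\rho(d,b)\big)e(d)+O(|h||\Phi|).
\]
Differentiating $V(p,p)=0$ shows that $\partial_pV=-\mathrm{Id}$ on the diagonal. So the second integrand is $-\nabla d\cdot\nabla b+O(|h||\nabla d||\nabla b|)$. Moreover,
\[
\int_\Omega\nabla d\cdot\nabla b=2E(b)-\int_\Omega h\cdot\Delta b+\int_{\partial\Omega}h\cdot\partial_\nu b ,
\]
and the middle term is $O(B\ell)$. The boundary term vanishes under \eqref{D}. Under \eqref{F}, the component of $h$ normal to $T_b\Sigma$ is $O(|h|^2)$. By the trace inequality and $|h|\le2$, the boundary term is then bounded by
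\[
C\int_{\partial\Omega}|h|^2|\nabla b|\lesssim\int_\Omega\big(|h||\nabla h||\nabla b|+|h|^2|\nabla b|+|h|^2|\nabla^2b|\big)\lesssim\big\||h||\nabla b|\big\|_2+B\ell .
\]
Since $|h|\le2$, we have $\|h\|_{2/\gamma}\lesssim\ell^\gamma$. H\"older's inequality, Lemma \ref{lem:Hopf} and \eqref{Morrey} give
\[
\int_\Omega|h||\Phi|\lesssim(\delta\ell)^\gamma,\qquad \big\||h||\nabla b|\big\|_2\lesssim(B\ell)^\gamma .
\]
Collecting the terms, we find
\begin{equation}\label{step1}
E(d)-E(b)=\int_\Omega\rho(d,b)\,e(d)+O(X^\gamma).
\end{equation}

\emph{Step 2: Freezing $b$.} Extend $h$ to $C^1_c(\RR^2)$ with $\|h\|_{L^2(\RR^2)}\lesssim\ell$ and $\|\nabla h\|_{L^2(\RR^2)}\lesssim1$. Then
\[
\int_\RR\sup_{x_1}|h(x_1,x_2)|^2\,dx_2\le2\int_{\RR^2}|h||\nabla h|\lesssim\ell .
\]
So $|h|\le c_0$ on every horizontal line, except for a set of heights of measure $O(\ell)$. The same holds for vertical lines. We can therefore choose a rectangular grid of mesh $O(\ell)$ on whose lines $|h|\le c_0$.

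The open rectangles of the grid cut $\Omega$ into finitely many cells $O$. For each cell choose $x_O\in\overline O$, with $x_O\in\partial\Omega$ if $\overline O$ meets $\partial\Omega$. Put $p_O=b(x_O)$. By \eqref{Morrey}, we have $|b-p_O|\le CX^\gamma\le c_0$ on $\overline O$. Consequently
\begin{equation}\label{step2}
\int_\Omega\rho(d,b)\,e(d)=\sum_O\int_O\rho(d,p_O)\,e(d)+O(X^\gamma),
\end{equation}
and $|d-p_O|\le2c_0$ on $\partial O\cap\Omega$.

\emph{Step 3: Counting in each cell.} Suppose that \eqref{D} holds, or that $\overline O$ does not meet $\partial\Omega$. Then $|d-p_O|\le2c_0$ on all of $\partial O$, and we apply Lemma \ref{lem:count} with $U=\SS^2\setminus\overline{B_{3c_0}(p_O)}$.

In the remaining case, $p_O\in\Sigma$ and $d(\partial O\cap\partial\Omega)\subset\Sigma$. We then apply Lemma \ref{lem:count} with $U=U_i\setminus\overline{B_{3c_0}(p_O)}$ for $i=1,2$, and use \eqref{onSigma} on $d^{-1}(\Sigma)$.

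In both cases the constants $C_U$ are uniformly bounded, and $\rho(\cdot,p_O)$ vanishes on the deleted ball. At points of $O$ where $d$ lies outside this ball, we have $|h|>c_0$. By \eqref{rhoint}, there is $q_O\in\Vv$ with
\[
\Big|\int_O\rho(d,p_O)\,e(d)-q_O\Big|\lesssim\int_{O\cap\{|h|>c_0\}}(|\Phi|+\delta^2).
\]
The set $\{|h|>c_0\}$ has measure $O(\ell^2)$. By Lemma \ref{lem:Hopf}, these errors add up to $O(\delta\ell+\delta^2\ell^2)$. Since $\Vv$ is closed under addition, \eqref{step1} and \eqref{step2} give \eqref{relative2}. \qed

\subsection*{Proof of Theorem \ref{ThmD}(2)}
We may assume that $\|\tau\|_2$ is small. Let $\delta\ge\|\tau\|_2$ be small and positive, and put $L=\log(1/\delta)$. It suffices to bound $\dist(E(d),\Vv)$ by $C\delta^{1+\theta}$. Below, $c$ denotes small positive constants.

By Lemma \ref{lem:Hopf},
\[
\int_\Omega\exp(v_++v_-)\lesssim\int_\Omega(|\alpha|+\delta)(|\beta|+\delta)\lesssim\delta .
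\]
By \eqref{JN}, both $v_+$ and $v_-$ are within $O(1)$ of their medians on half of $\Omega$. Hence $\bar v_++\bar v_-\le-L+C$. The roles of $\alpha$ and $\beta$ are symmetric in what follows, so we assume $\bar v_-\le\bar v_+$. Then $\bar v_-\le-L/2+C$.

Let $Z$ be the set where $|v_+-\bar v_+|>L/16$ or $|v_--\bar v_-|>L/16$. By \eqref{JN}, $|Z|\lesssim\delta^c$. Outside $Z$ we have $|\beta|\lesssim\delta^{7/16}$, while $\int_Z|\beta|\lesssim|Z|^{1/2}$. We record the consequence
\begin{equation}\label{onetype}
\min(\|\alpha\|_1,\|\beta\|_1)\lesssim\delta^c .
\end{equation}

\emph{Case 1: $\bar v_+>-L/8$.} Outside $Z$ we have $|\alpha|\gtrsim\delta^{3/16}$. Thus $|\beta|\lesssim\delta^{1/4}|\alpha|$ and $\mm\lesssim\delta^{1/4}|\Phi|$ there. By Lemma \ref{lem:Hopf},
\[
\int_\Omega\mm\lesssim\delta^{1/4}\int_\Omega|\Phi|+\int_Z|\Phi|\lesssim\delta^{5/4}+\delta|Z|^{1/2}.
\]
The conclusion follows from \eqref{quant}.

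\emph{Case 2: $\bar v_+\le-L/8$.} Outside $Z$ we have $|\nabla d|\lesssim\delta^{1/16}$, and so $\|\nabla d\|_1\lesssim\delta^c$. By the Sobolev--Poincar\'e and trace inequalities, $d$ is within $O(\delta^c)$ of its mean both in $L^2(\Omega)$ and in $L^1(\partial\Omega)$. Since $d(\partial\Omega)\subset\Sigma$, there is $p\in\Sigma$ with $\|d-p\|_2\lesssim\delta^c$. The constant map $b=p$ is admissible, and \eqref{relative2} with $B=0$ gives
\[
\dist(E(d),\Vv)\lesssim\delta^{(1+c)\gamma}.
\]
The number $c$ does not depend on $\gamma$. We finish by choosing $\gamma$ close to $1$. \qed

\section{Continuity at singular times: proof of Theorem \ref{ThmA}}\label{sec5}

In this section constants may also depend on the solution. Choose $\sigma_0\in(0,1)$ so that $T$ is the only $T_i$ in $[T-\sigma_0,T+\sigma_0]$, and put $D=1+\Dd$. The set $\{d(t):T\le t\le T+\sigma_0\}$ is compact in $H^1$. By Lemmas \ref{lem:Stokes} and \ref{lem:H2},
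\begin{equation}\label{basic}
\|u(t)\|_{H^1}\lesssim D(t)\quad(0<|t-T|\le\sigma_0),\qquad \|d(t')\|_{H^2}\lesssim D(t')\quad(T<t'\le T+\sigma_0).
\end{equation}
For $0<\sigma<\sigma_0$ define
\[
Y(\sigma)=\int_{T-\sigma}^{T+\sigma}D^2\,dt,\qquad Q(\sigma)^2=\sigma Y'(\sigma)=\sigma\big(D(T-\sigma)^2+D(T+\sigma)^2\big).
\]
We will bound $Y$ by a power of $Q$ arbitrarily close to $2$.

\medskip

\emph{Step 1: Displacement of the director.} Let $T<t'\le T+\sigma_0$ and $b=d(t')$. Since $u$ is divergence free and tangent to $\partial\Omega$,
\[
\frac12\frac{d}{dt}\|d-b\|_2^2=\int_\Omega(d-b)\cdot\big(\tau(d)-u\cdot\nabla b\big).
\]
By \eqref{GN} and \eqref{basic}, $\|u(t)\cdot\nabla b\|_2\le\|u(t)\|_4\|\nabla b\|_4\lesssim D(t)+D(t')$. The map $t\mapsto d(t)$ is continuous in $L^2$ across $T$. Therefore, for $T-\sigma_0\le t<t'$,
\begin{equation}\label{displace}
\|d(t)-d(t')\|_2\lesssim\int_t^{t'}D+(t'-t)D(t').
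\end{equation}
In Steps 1--3 we now take $t=T-\sigma$ and $t'=T+\sigma$. The right side of \eqref{displace} is then $O(\sigma^{1/2}(Y^{1/2}+Q))$, while
\[
1+\|\tau(d(t))\|_2+\|\nabla d(t')\|_{H^1}\lesssim\sigma^{-1/2}Q .
\]
The powers of $\sigma$ cancel in \eqref{relative}, and we obtain
\begin{equation}\label{elastic}
\dist\big(E(d(t))-E(d(t')),\Vv\big)\lesssim(QY^{1/2}+Q^2)^\gamma .
\end{equation}

\emph{Step 2: The kinetic energy.} Let $v=u(t)+u(t')$, so that $\|v\|_{H^1}\lesssim\sigma^{-1/2}Q$ and
\[
\|u(t')\|_2^2-\|u(t)\|_2^2=\int_\Omega v\cdot(u(t')-u(t)).
\]
Let $\varphi$ be the spectral projection of $v$ onto $\bbA\le1/\sigma$. By Lemma \ref{lem:Stokes},
\[
\Big|\int_\Omega(v-\varphi)\cdot(u(t')-u(t))\Big|\lesssim\sigma\|v\|_{H^1}\|u(t')-u(t)\|_{H^1}\lesssim Q^2 .
\]
We also have $\|\varphi\|_{H^1}\lesssim\sigma^{-1/2}Q$ and $\|\varphi\|_{H^2}\lesssim\sigma^{-1}Q$. By \eqref{GN}, $\|\nabla\varphi\|_{2/\gamma}\lesssim\sigma^{\gamma/2-1}Q$.

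We use $\varphi$ in \eqref{laws}. At each time, \eqref{GN} gives $\|u\otimes u-2\DD u\|_2\lesssim D$. Lemma \ref{lem:Hopf} and \eqref{algebra} give $\|S(d)\|_{2/(2-\gamma)}\lesssim D^\gamma$. Hence
\[
\Big|\int_\Omega\varphi\cdot(u(t')-u(t))\Big|\lesssim\sigma^{-1/2}Q\int_t^{t'}D+\sigma^{\gamma/2-1}Q\int_t^{t'}D^\gamma\lesssim QY^{1/2}+QY^{\gamma/2}.
\]
Recall that $Y$ is bounded. Combining these estimates with \eqref{elastic}, we find that whenever $Q\le1$,
\begin{equation}\label{total}
\dist\big(\Ee(T-\sigma)-\Ee(T+\sigma),\Vv\big)\lesssim(QY^{1/2}+Q^2)^\gamma .
\end{equation}

\emph{Step 3: Decay of the dissipation.} Let $q=\lim_{t\nearrow T}\Ee(t)-\Ee(T)$. By \eqref{laws},
\[
\Ee(T-\sigma)-\Ee(T+\sigma)=q+\int_{T-\sigma}^{T+\sigma}\Dd^2 .
\]
Since $\int_0^{\sigma_0}Q^2\,d\sigma/\sigma<\infty$, we have $Q\to0$ along some sequence $\sigma\to0$. So \eqref{total} shows that $q\in\Vv$.

Note that $2\sigma\le Q^2$, so $Y$ is small whenever $Q$ is small. As $\Vv$ is locally finite, there is $Q_0\in(0,1)$ such that, when $Q\le Q_0$, the distance in \eqref{total} is attained at $q$. In that case
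\[
Y\le2\int_{T-\sigma}^{T+\sigma}\Dd^2+4\sigma\lesssim Q^\gamma Y^{\gamma/2}+Q^{2\gamma}.
\]
Young's inequality gives $Y\lesssim Q^{2\gamma/(2-\gamma)}$. This bound is trivial when $Q>Q_0$, so it holds for all $\sigma\in(0,\sigma_0)$.

Given $K>0$, choose $\gamma$ with $(2-\gamma)/\gamma=1+1/K$. We have shown that $Y^{1+1/K}\lesssim\sigma Y'$, or equivalently $(Y^{-1/K})'\le-c/\sigma$. Integrating from $\sigma$ to $\sigma_0$ gives
\begin{equation}\label{decay}
Y(\sigma)\le C_K\big(\log(\sigma_0/\sigma)\big)^{-K}.
\end{equation}
This proves (2).

\emph{Step 4: Continuity.} For large $n$ put $Y_n=Y(4^{-n})$. Choose $t_n\in(T+\frac124^{-n},T+4^{-n})$ with $D(t_n)^2\le2\cdot4^nY_n$. By \eqref{basic} and \eqref{displace},
\[
\|d(t_n)\|_{H^2}\lesssim2^nY_n^{1/2},\qquad \|d(t_n)-d(t_{n+1})\|_2\lesssim2^{-n}Y_n^{1/2}.
\]
The second inequality in \eqref{GN} yields $\|d(t_n)-d(t_{n+1})\|_\infty\lesssim Y_n^{1/2}$. By \eqref{decay}, $Y_n$ decays faster than any power of $n$. So $d(t_n)$ converges uniformly on $\overline\Omega$, and its limit is $d(T)$. If $|x-x'|\le2^{-n}$, then \eqref{Morrey} with exponent $\frac12$ gives
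\[
|d(x,T)-d(x',T)|\lesssim\sum_{m\ge n}Y_m^{1/2}+Y_n^{1/4}.
\]
The right side again decays faster than any power of $n$, which proves (1).

Finally, apply Lemma \ref{lem:velocity} with $t_0<T$ close to $T$. It shows that on $[t_0,T)$ the function $u$ is uniformly close in $L^2$ to one that is continuous up to $T$. Thus $u(t)$ converges strongly as $t\nearrow T$, and the limit is $u(T)$ by weak continuity. Since $q\in\Vv$, this proves (3). \qed

\section{Eternal behavior: proofs of Theorem \ref{ThmB} and Theorem \ref{ThmC}}\label{sec6}

Let $\Omega$ be simply connected and assume \eqref{F}. The space $\mathbf V$ contains a nonzero rigid motion only if $\Omega$ is a disk. In that case \eqref{laws} with $\varphi=x^\perp$ shows that $\int u\cdot x^\perp$ is conserved. So $\tilde u(t)$ is orthogonal to $x^\perp$ for all $t$.

The change of variables \eqref{frame} adds $2\omega\tilde u^\perp-\omega^2x$ to the left side of the momentum equation and preserves everything else. This field is curl free, so it can be absorbed in the pressure. Hence $(\tilde u,\tilde d)$ is a Struwe solution with the same dissipation and no larger energy. From now on we work with this solution and drop the tildes.

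By Lemma \ref{lem:Stokes} and the third equation of \eqref{LCF},
\begin{equation}\label{speed}
\|u\|_{H^1}+\|d_t\|_1\lesssim\Dd .
\end{equation}
By \eqref{Loj} and \eqref{speed}, we have $\dist(\Ee,\Vv)\lesssim\Dd^{1+\theta}+\Dd^2$. The left side is bounded, and so
\begin{equation}\label{LojE}
\dist(\Ee,\Vv)\lesssim\Dd^{1+\theta}.
\end{equation}
Where $\Ee\notin\Vv$, this gives $\Dd\lesssim-\Ee'\,\dist(\Ee,\Vv)^{-1/(1+\theta)}$. The times with $\Ee\in\Vv$ and $\Dd>0$ form a finite set, and $\Ee$ is nonincreasing across the $T_i$. Therefore
\begin{equation}\label{length}
\int_{t_1}^{t_2}\Dd\,dt\lesssim\int_{\Ee(t_2)}^{\Ee(t_1)}\dist(r,\Vv)^{-1/(1+\theta)}\,dr\qquad(0\le t_1<t_2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmB}]
The set $\Vv$ is locally finite and $1/(1+\theta)<1$. So the integrand on the right of \eqref{length} is integrable on $[0,\Lambda]$, which proves (1).

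Choose $t_k\to\infty$ with $\Dd(t_k)\to0$. By \eqref{LojE}, the limit $\Ee_\infty=\lim_{t\to\infty}\Ee(t)$ belongs to $\Vv$. For large $t$, the function $H=\Ee-\Ee_\infty$ equals $\dist(\Ee,\Vv)$, and so $H'\le-cH^{2/(1+\theta)}$. Together with \eqref{length}, this gives
\[
H(t)=O\big(t^{-\frac{1+\theta}{1-\theta}}\big),\qquad \int_t^\infty\Dd\lesssim H(t)^{\frac{\theta}{1+\theta}}=O\big(t^{-\frac{\theta}{1-\theta}}\big).
\]
By \eqref{speed}, $d(t)$ converges in $L^1$ at this rate to a map $d_\infty$. Since $|d|=1$ and the energy is bounded, the convergence also holds in $L^2$ at a polynomial rate, and weakly in $H^1$.

For the velocity, use Lemma \ref{lem:velocity} and average over $t_0\in(t-1,t)$. By \eqref{speed},
\[
\|u(t)\|_2^2\lesssim\int_{t-1}^t\Dd^2\le H(t-1)
\]
for large $t$. This gives the rate in (2), and shows that $E(d(t))\to\Ee_\infty$.

By \eqref{onetype}, along a subsequence of $t_k$ one of $\alpha,\beta$ tends to zero in $L^1$. Both expressions pass to weak $H^1$ limits. Hence $d_\infty$ is holomorphic or antiholomorphic, with finite energy and with trace in $\Sigma$. The integral of the Jacobian is unchanged by variations that keep the boundary values in $\Sigma$. So $d_\infty$ is a stationary harmonic map with free boundary. In dimension two such maps are smooth up to the boundary \cite{Scheven}. Thus $d_\infty$ is admissible, and (2) is proved.

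Finally, \eqref{relative} with $d=d(t_k)$ and $b=d_\infty$ shows that $\Ee_\infty-E(d_\infty)\in\Vv$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Put $E_*=E(d_*)$ and $\mathcal A(d)=\int_\Omega\Jj$. Then $|\mathcal A(d)|\le E(d)$, and $\mathcal A$ is continuous on $H^1(\Omega,\SS^2)$. Letting $\delta\to0$ in \eqref{onetype} shows that $d_*$ is holomorphic or antiholomorphic. Hence $|\mathcal A(d_*)|=E_*$.

For admissible $d$ we have $\mathcal A(d)=n_1a_1+n_2a_2$, where $n_i$ is the degree of $d$ over $U_i$ and $|n_i|a_i\le E(d)$. So $\mathcal A$ takes finitely many values on admissible maps of bounded energy. After decreasing $\epsilon$, it follows that
\begin{equation}\label{minimal}
E(d)\ge E_*\quad\text{for all admissible $d$ with }\|d-d_*\|_{H^1}<\epsilon .
\end{equation}
Weak convergence together with convergence of the norms implies strong convergence. So there is $\eta_1>0$ such that, for $d\in H^1(\Omega,\SS^2)$,
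\begin{equation}\label{close}
\|d-d_*\|_1\le\eta_1\ \text{ and }\ E(d)\le E_*+\eta_1\quad\Longrightarrow\quad\|d-d_*\|_{H^1}<\epsilon/2 .
\end{equation}

In the rotating frame, the initial velocity is the projection of $u(0)-\omega_*x^\perp$ orthogonal to the rigid motions in $\mathbf V$. Thus $\Ee(0)\le E_*+C\eta$, which is at most $E_*+\eta_1$ for small $\eta$. Let $[0,t_*)$ be the maximal interval on which $\|d(t)-d_*\|_1<\eta_1$. On this interval \eqref{close}, \eqref{minimal} and right continuity give
\[
E_*\le E(d(t))\le\Ee(t)\le E_*+C\eta .
\]
By \eqref{speed} and \eqref{length}, $\|d(t)-d(0)\|_1\lesssim\eta^{\theta/(1+\theta)}$ for $t<t_*$. If $\eta$ is small enough, this forces $t_*=\infty$. Then $\|d(t)-d_*\|_{H^1}<\epsilon/2$ and $\frac12\|u(t)\|_2^2\le C\eta$ for all $t$, and the theorem follows.
\end{proof}

\end{document}
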